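\documentclass[11pt,letterpaper]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsthm,mathtools}
\usepackage{lmodern,microtype,geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\e}{\mathrm{e}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\fa}{\mathfrak{a}}

\title[Abelian groups and primitive lattice points]{Large oscillations in the counting of abelian groups and primitive lattice points}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 11N45; Secondary 11N37, 11P21}

\begin{document}

\begin{abstract}
We prove that the error term in the number of abelian groups of order at most $x$ is $\Omega_\pm\big(x^{1/6}\exp(c\sqrt{\log x}/\log\log x)\big)$ for an explicit $c>0$.
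Thus the conjectured bound $O(x^{1/6+\epsilon})$ cannot hold with a power of $\log x$ in place of $x^\epsilon$, although it does so in mean square.
This improves on the bound $\Omega(x^{1/6}\sqrt{\log x})$ of Balasubramanian and Ramachandra and gives both signs.
We obtain a gain of the same shape over $x^{1/4}$ in the primitive circle problem and in the squarefree divisor problem.
The proofs are unconditional and use a resonator with rational frequencies.
\end{abstract}
\maketitle

\section{Introduction and main results}

Let $a(n)$ be the number of isomorphism classes of abelian groups of order $n$, so that $\sum_{n\geq1}a(n)n^{-s}=\zeta(s)\zeta(2s)\zeta(3s)\cdots$, and put
\[
\Delta(x):=\sum_{n\leq x}a(n)-\sum_{j=1}^{5}A_jx^{1/j},\qquad A_j:=\prod_{l\geq1,\ l\neq j}\zeta(l/j).
\]
The problem of finding the size of this error term goes back to Erd\H{o}s and Szekeres \cite{ES}.
It is conjectured that $\Delta(x)\ll x^{1/6+\epsilon}$.
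Robert and Sargos \cite{RS} proved that $\Delta(x)\ll x^{1/4+\epsilon}$, and Heath-Brown \cite{HB} established the conjecture on average in the strong form
\begin{equation}\label{eq:meansquare}
\int_1^X\Delta(x)^2\dd x\ll X^{4/3}(\log X)^{89}.
\end{equation}
As for lower bounds, Balasubramanian and Ramachandra \cite{BR} showed in 1981 that
\begin{equation}\label{eq:BR}
\Delta(x)=\Omega\big(x^{1/6}(\log x)^{1/2}\big).
\end{equation}

We pause to fix the notation.
For $g>0$, the statements $f=\Omega(g)$, $f=\Omega_+(g)$ and $f=\Omega_-(g)$ say that $|f|/g$, $f/g$ and $-f/g$, respectively, have a positive upper limit at infinity, and $\Omega_\pm$ stands for the last two together.
The letter $p$ denotes a prime, $\e(x):=e^{2\pi ix}$, and implied constants may depend on $\epsilon$ and on any parameter that has been declared fixed.
We also set
\[
\cL(x):=\exp\left(\frac{\sqrt{\log x}}{\log\log x}\right).
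\]

To our knowledge \eqref{eq:BR} has not been improved, and less has been recorded when the sign is prescribed.
With further main terms subtracted, \cite{BR} gives $\Omega_\pm(x^{92/1221})$, and Sankaranarayanan and Srinivas \cite{SS} raised the exponent to $1/10$.
Mahatab \cite{MahThesis} obtained $\Omega_\pm(x^{1/6-\epsilon})$ subject to a bound for the fourth moment of $\Delta(x)$.
The estimates \eqref{eq:meansquare} and \eqref{eq:BR} leave open whether $\Delta(x)\ll x^{1/6}(\log x)^A$ for some $A$.
Our first result shows that such a bound fails, in both directions and in every large dyadic interval.

\begin{thm}\label{thm:abelian}
Fix $0<c<\sqrt{2/27}=0.272\ldots$. For every sufficiently large $X$ there are $x_+,x_-\in[X,2X]$ such that
\[
\Delta(x_+)\geq X^{1/6}\cL(X)^c\qquad\text{and}\qquad\Delta(x_-)\leq-X^{1/6}\cL(X)^c.
\]
In particular,
\[
\Delta(x)=\Omega_\pm\left(x^{1/6}\exp\left(\frac{c\sqrt{\log x}}{\log\log x}\right)\right).
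\]
\end{thm}

The same behaviour occurs when a coprimality condition is imposed in the circle problem or in the divisor problem. Let
\begin{align*}
P^*(x)&:=\#\{(m,n)\in\mathbb{Z}^2:m^2+n^2\leq x,\ \gcd(m,n)=1\}-\frac{6x}{\pi},\\
\Delta^*(x)&:=\sum_{n\leq x}2^{\omega(n)}-\frac{x}{\zeta(2)}\left(\log x+2\gamma-1-2\frac{\zeta'(2)}{\zeta(2)}\right),
\end{align*}
where $\omega(n)$ is the number of distinct prime factors of $n$.
These are the error terms in the \emph{primitive circle problem} and the \emph{squarefree divisor problem}.
Both are expected to be $O(x^{1/4+\epsilon})$. For upper bounds under the Riemann hypothesis see Wu \cite{Wu} and Baker \cite{Baker}.
Nowak \cite{Nowak} proved that $|P^*(x)|\gg x^{1/4}$ on average, and Kaczorowski and Wiertelak \cite{KW} obtained an $\Omega$-result for $\Delta^*(x)$ that exceeds $x^{1/4}$ by a factor made up of iterated logarithms.

\begin{thm}\label{thm:primitive}
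Fix $0<c<1/\sqrt2$ and let $E$ be either $P^*$ or $\Delta^*$. Then
\[
E(x)=\Omega_\pm\left(x^{1/4}\exp\left(\frac{c\sqrt{\log x}}{\log\log x}\right)\right).
\]
Moreover, for every sufficiently large $X$ there is an $x\in[X,2X]$ with $|E(x)|\geq X^{1/4}\cL(X)^c$.
\end{thm}

\begin{rem}
Without the coprimality condition the picture is different. The $\Omega$-results of Lamzouri \cite{Lamzouri} for the circle and divisor problems have the size $(x\log x)^{1/4}$ times a power of $\log\log x$, and they are conjectured to be sharp.
\end{rem}

What matters in Theorem \ref{thm:abelian} is the factor $\zeta(s)\zeta(2s)\zeta(3s)$ of the generating series, and we shall prove it in the following form.

\begin{thm}\label{thm:general}
Fix integers $0\leq d_j\leq j$, $j\geq1$, with $d_1=d_2=d_3=1$, and let
\[
D(s)=\sum_{n\geq1}f(n)n^{-s}:=\prod_{j\geq1}\zeta(js)^{d_j}.
\]
Let $M(x)$ be the sum of the residues of $D(s)x^s/s$ at $s=1,\frac12,\frac13,\frac14,\frac15$.
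Then Theorem \ref{thm:abelian} holds with $\sum_{n\leq x}f(n)-M(x)$ in place of $\Delta(x)$.
\end{thm}

We describe the argument informally.
After normalisation and a change of variable, each of these error terms has a formal trigonometric expansion that contains the terms
\begin{equation}\label{eq:model}
\sum_{d\geq1}\frac{\varepsilon_d}{\sqrt d}\cos\left(\frac{2\pi y}{d}-\vartheta\right),
\end{equation}
with $\varepsilon_d=1$ for abelian groups and $\varepsilon_d=\mu(d)$ in Theorem \ref{thm:primitive}.
We detect large values by the resonance method of Voronin \cite{Voronin} and Soundararajan \cite{Sound}, in the additive form due to Sourmelidis \cite{Sourmelidis} and Mahatab \cite{Mah}: the error term is averaged against $|R(y)|^2$, where $R$ is a trigonometric polynomial whose frequencies are integer combinations of those to be amplified.
For general frequencies the resonator in \cite{Sourmelidis} uses up to $2^M$ terms to amplify $M$ of them.
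The frequencies in \eqref{eq:model}, however, satisfy many linear relations.
A resonator with the $Q$ frequencies $j/Q$, $0\leq j<Q$, amplifies $1/d$ for all divisors $d>1$ of $Q$ at once, and $\sum_{d\mid Q}d^{-1/2}$ can be as large as $\cL(Q)^{2+o(1)}$.

The closest earlier result that we know of is due to Chamizo and Pastor \cite{CP}.
They obtained an $\Omega_-$-result with a gain of this shape for lattice points in a parabolic region, where Gauss sums give an exact formula for the error term as a sum over divisors.
No such formula is available in our problems, and the main work is to evaluate the Fourier coefficients of the error term at all the frequencies $j/Q$, with $Q$ as large as a power of $x$.
This is done in Proposition \ref{prop:coefficients}, which does not require positive coefficients.
Separate arguments then produce negative values when $\varepsilon_d=1$ and overcome the cancellation in $\mu(d)$.

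The theorems are proved in Section \ref{sec:proofs}, and Section \ref{sec:applications} contains three further examples. In the last section we discuss related methods and the limit of ours.

\section{Proofs of the main results}\label{sec:proofs}

We treat all the problems together. Write
\[
D(s)=\sum_{n\geq1}\frac{f(n)}{n^s}=\zeta(s)L((k-1)s,\chi)B(s),\qquad B(s)=\sum_{m\geq1}\frac{b(m)}{m^s},
\]
where the data are given by the following table.
\[
\renewcommand{\arraystretch}{1.3}
\begin{array}{l|ccccccc}
&k&\chi&q&\fa&B(s)&\tau&\theta\\\hline
\text{(A) Theorem \ref{thm:general}}&3&1&1&0&\prod_{j\geq3}\zeta(js)^{d_j}&7/10&1/18\\
\text{(B) primitive circle}&2&\chi_4&4&1&1/\zeta(2s)&3/2&1/4\\
\text{(C) squarefree divisors}&2&1&1&0&1/\zeta(2s)&3/2&1/4
\end{array}
\]
Here $\chi_4$ is the non-principal character modulo $4$, and $q$ and $\fa$ are the conductor and the parity of $\chi$. The numbers $\tau$ and $\theta$ will appear below.
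In cases (B) and (C) let $M(x)$ be the residue of $D(s)x^s/s$ at $s=1$.
In all cases put $E(x):=\sum_{n\leq x}f(n)-M(x)$, so that $E=P^*/4$ in (B) and $E=\Delta^*$ in (C).
We set $\kappa:=1/k$, $\kappa':=1-1/k$ and
\[
\nu_n:=n^{1/k},\qquad\lambda:=\kappa^{-\kappa}(q\kappa')^{-\kappa'}\geq1,\qquad\vartheta:=\frac\pi4+\frac{\pi\fa}{2},\qquad C:=\frac{\sqrt{q\kappa\kappa'}}{\pi}.
\]
The function to be studied is
\[
F(y):=y^{-1/2}E\big((y/\lambda)^k\big).
\]

Let $f_0(n)\geq0$ be the Dirichlet coefficients of $\zeta(s)L((k-1)s,\chi)$ and $N_0(y):=\sum_{\lambda\nu_n\leq y}f_0(n)$. Then
\begin{equation}\label{eq:convolution}
\sum_{\lambda\nu_n\leq y}f(n)=\sum_{m\geq1}b(m)N_0(y/\nu_m).
\end{equation}
Since $B(s)$ converges absolutely for $\Re s>1/k$, we have
\begin{equation}\label{eq:bsum}
\sum_{\nu_m\leq Z}|b(m)|\ll Z^{1+\epsilon}.
\end{equation}
We also need the multiplicative function
\[
h(n):=\sum_{n_1n_2^{k-1}=n}\chi(n_2)n_1^{\kappa/2-1}n_2^{\kappa'/2-1}=
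\begin{cases}
n^{-1/3}\sum_{n_1n_2^2=n}n_1^{-1/2}&\text{if }k=3,\\
n^{-3/4}f_0(n)&\text{if }k=2,
\end{cases}
\]
which satisfies $0\leq h(n)\ll1$. We let $h$ vanish at non-integers.

The first lemma is a smoothed formula of Vorono\"i type. The argument is classical, and we include it in order to cover the three cases at once.

\begin{lem}\label{lem:voronoi}
Fix an integer $K\geq3$. Let $\varphi(s):=\lambda^{-s}\zeta(\kappa s)L(\kappa's,\chi)$ and let $M_0(r)$ be the sum of all the residues of $\varphi(s)r^s/s$.
There are constants $C_0=Ce^{-i\vartheta},C_1,\dots,C_{K-1}$ such that, for $U\geq1$ and any smooth complex-valued $g$ supported in $[U,2U]$,
\[
\int g(r)\big(N_0(r)-M_0(r)\big)\dd r=\sum_{l=0}^{K-1}\sum_{n\geq1}h(n)\int\frac{g(r)r^{1/2}}{(\nu_nr)^l}\Re\big(C_l\e(\nu_nr)\big)\dd r+O\big(U^{2-K}\max|g|\big).
\]
\end{lem}

\begin{proof}
The function $G(s):=\int g(r)r^s\dd r$ is entire and decays rapidly in vertical strips, and $\varphi(s)=\sum_nf_0(n)(\lambda\nu_n)^{-s}$ for $\Re s>k$.
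By Mellin inversion and a shift of the contour, the left-hand side equals
\[
\frac1{2\pi i}\int_{(1-K)}\varphi(s)G(s)\frac{\mathrm{d}s}{s}.
\]
On the line $s=1-K+it$ the functional equations give $\varphi(s)=\Lambda(s)\sum_nh(n)\nu_n^{s-1/2}$, where the series converges absolutely and
\[
\Lambda(s)=\frac{\sqrt q}{\pi^2}\big(2\pi\kappa^\kappa(\kappa')^{\kappa'}\big)^s\,\Gamma(1-\kappa s)\Gamma(1-\kappa's)\sin\frac{\pi\kappa s}2\sin\frac{\pi(\kappa's+\fa)}2.
\]
As $|t|\to\infty$, the product of the sines is $-\frac12\cos\frac{\pi(s+\fa)}2\,(1+O(e^{-|t|}))$.
By Stirling's series, the quotient
\[
\frac{\big(\kappa^\kappa(\kappa')^{\kappa'}\big)^s\,\Gamma(1-\kappa s)\Gamma(1-\kappa's)}{s\,\Gamma(\frac12-s)}
\]
has an asymptotic expansion in powers of $1/s$, with real coefficients and constant term $-\sqrt{2\pi\kappa\kappa'}$.
Also $\Gamma(\frac12-s)/\Gamma(\frac12-l-s)$ is a real polynomial of degree $l$, and $\Gamma(\frac12-s)\cos\frac{\pi(s+\fa)}2\ll(1+|t|)^{K-1}$.
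Hence there are real numbers $\gamma_l$, with $\gamma_0=C/\sqrt{2\pi}$, such that on the whole line
\begin{equation}\label{eq:stirling}
\frac{\Lambda(s)}s=(2\pi)^s\cos\frac{\pi(s+\fa)}2\sum_{l=0}^{K-1}\gamma_l\,\Gamma(\tfrac12-l-s)+O\left(\frac1{1+|t|}\right).
\end{equation}
By the Cauchy--Schwarz inequality and Plancherel's theorem, the error term contributes
\[
\ll\left(\int|G(1-K+it)|^2\dd t\right)^{1/2}\ll\left(\int|g(r)|^2r^{3-2K}\dd r\right)^{1/2}\ll U^{2-K}\max|g|.
\]

Now let $\beta=\frac12-l>1-K$. For $\Re\xi>0$ we have $e^{-\xi}=\frac1{2\pi i}\int_{(1-K)}\Gamma(\beta-s)\xi^{s-\beta}\dd s$.
We take $\xi=2\pi\nu_nre^{i\phi}$, integrate against $g(r)r^\beta$, and let $\phi\to\pm\pi/2$, which the decay of $G$ permits. Combining the two limits gives
\begin{multline*}
\frac1{2\pi i}\int_{(1-K)}(2\pi\nu_n)^s\,\Gamma(\beta-s)\cos\frac{\pi(s+\fa)}2\,G(s)\dd s\\
=\int g(r)(2\pi\nu_nr)^\beta\cos\left(2\pi\nu_nr-\frac{\pi(\beta+\fa)}2\right)\dd r.
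\end{multline*}
Applying this to each term of \eqref{eq:stirling} proves the lemma with $C_l=\gamma_l(2\pi)^{1/2-l}i^le^{-i\vartheta}$.
\end{proof}

Next we bound the mass of $h$ in a short range of frequencies. It will be essential that $\tau>1/2$.

\begin{lem}\label{lem:window}
For $W>0$ and $0\leq\delta\leq W/2$ we have
\[
\sum_{|\nu_n-W|\leq\delta}h(n)\ll W^\epsilon\big(W^{-\tau}+\delta W^{-1/2}\big).
\]
\end{lem}

\begin{proof}
The sum is empty unless $W\geq2/3$. If $k=2$, it has $O(1+\delta W)$ terms, each of size $O(W^{-3/2+\epsilon})$, and the claim follows.

Let $k=3$, $T:=W^3$, $T_\pm:=(W\pm\delta)^3$ and $\eta:=\delta/W$.
For $1\leq U\ll T$ let $S(U)$ count the pairs $(n_1,n_2)$ with $U\leq n_1<2U$ and $T_-\leq n_1n_2^2\leq T_+$.
Our sum is $\ll W^{-1}\sum_UU^{-1/2}S(U)$, where $U$ runs over powers of $2$. It therefore suffices to show that
\begin{equation}\label{eq:SU}
U^{-1/2}S(U)\ll T^{1/10}+\eta T^{1/2}.
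\end{equation}
For given $n_1$, the variable $n_2$ lies in an interval of length $O(\eta\sqrt{T/U})$. For given $n_2\asymp\sqrt{T/U}$, the variable $n_1$ lies in an interval of length $O(\eta U)$. Thus
\[
S(U)\ll\min\big(U,\sqrt{T/U}\big)+\eta\sqrt{TU},
\]
which gives \eqref{eq:SU} unless $T^{1/5}<U<T^{2/5}$.

In the remaining range we use van der Corput's theorem (see \cite[Chapter 1]{Kraetzel}): if $\psi(x):=x-\lfloor x\rfloor-\frac12$ and $\phi$ is a real function on $[U,2U]$ with a continuous monotonic second derivative satisfying $|\phi''|\asymp\rho$, then
\[
\sum_{U\leq n<2U}\psi(\phi(n))\ll U\rho^{1/3}+\rho^{-1/2}.
\]
An interval $(x_1,x_2]$ contains $x_2-x_1+\psi(x_1)-\psi(x_2)$ integers.
We count $n_2$ in this way, after decreasing $T_-$ by an arbitrarily small amount to include the left endpoint.
Taking $\phi(x)=\sqrt{T_\pm/x}$ and $\rho=T^{1/2}U^{-5/2}$, we find
\[
U^{-1/2}S(U)\ll\eta T^{1/2}+T^{1/6}U^{-1/3}+T^{-1/4}U^{3/4}.
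\]
This implies \eqref{eq:SU} for $T^{1/5}<U<T^{2/5}$.
\end{proof}

Fix a smooth function $w\geq0$, supported in $[1,5/4]$, with integral $1$. For $Y\geq1$ and real $\alpha$ let
\[
I(\alpha)=I(\alpha;Y):=\frac1Y\int w\Big(\frac yY\Big)F(y)\e(-\alpha y)\dd y,
\]
and for rational $\alpha>0$ let
\[
c(\alpha):=\sum_{n/m=\alpha^k}b(m)h(n)\nu_m^{-1/2}.
\]
Lemma \ref{lem:window} with $\delta=0$ gives $h(n)\ll\nu_n^{-\tau+\epsilon}$. In view of \eqref{eq:bsum}, the series converges absolutely and
\begin{equation}\label{eq:tail}
\sum_{\substack{n/m=\alpha^k\\\nu_m>Z}}|b(m)|h(n)\nu_m^{-1/2}\ll\alpha^{-\tau}Z^{1/2-\tau+\epsilon},\qquad0<\alpha\leq1,\quad Z\geq\tfrac12.
\end{equation}

\begin{prop}\label{prop:coefficients}
Fix $0<\theta_1<\theta$. For large $Y$ and any positive integer $Q\leq Y^{\theta_1}$,
\[
\sum_{j=1}^Q\left|I\Big(\frac jQ\Big)-\frac{C_0}2c\Big(\frac jQ\Big)\right|\ll1.
\]
\end{prop}

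\begin{proof}
Let $\alpha=j/Q$, so that $Y^{-1/4}\leq\alpha\leq1$. Fix a small $\epsilon>0$ and put
\[
Z_0:=Y^{1/k-\epsilon}Q^{-1}\alpha^{1/k-1},\qquad Z_1:=Y^{1-1/(2k)}.
\]
Since $1/Q\leq\alpha\leq1$, we have $1\leq Z_0\leq Y^{1/k}\leq Z_1$.
Both $M((y/\lambda)^k)$ and $M_0(y)$ are finite linear combinations of products of a power of $y$ and a power of $\log y$.
As $\alpha Y\geq Y^{3/4}$, repeated partial integration shows that their contributions to the integrals below are $O(Y^{-10})$.
In particular, \eqref{eq:convolution} gives
\[
I(\alpha)=\sum_{\nu_m\leq2Y}b(m)I_m+O(Y^{-10}),\qquad I_m:=\frac1Y\int w\Big(\frac yY\Big)y^{-1/2}N_0\Big(\frac y{\nu_m}\Big)\e(-\alpha y)\dd y.
\]

Suppose first that $Z_1<\nu_m\leq2Y$. Since $N_0$ is non-decreasing, the total variation of $w(y/Y)y^{-1/2}N_0(y/\nu_m)$ is $O(Y^{-1/2+\epsilon}(Y/\nu_m)^k)$. One partial integration and \eqref{eq:bsum} yield
\begin{equation}\label{eq:large}
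\sum_{Z_1<\nu_m\leq2Y}|b(m)I_m|\ll\alpha^{-1}Y^{k-3/2+2\epsilon}Z_1^{1-k}=\alpha^{-1}Y^{-1/(2k)+2\epsilon}.
\end{equation}

Suppose next that $\nu_m\leq Z_1$, and put $U:=Y/\nu_m\geq Y^{1/6}$. Then $I_m=\nu_m^{-1/2}\int g(r)N_0(r)\dd r$ with
\[
g(r):=U^{-1}w(r/U)r^{-1/2}\e(-\alpha\nu_mr).
\]
We apply Lemma \ref{lem:voronoi} with $K=62$, so that its error term is $O(Y^{-10})$. The integrals that arise are
\[
\int\frac{g(r)r^{1/2}}{(\nu_nr)^l}\e(\pm\nu_nr)\dd r=(\nu_nU)^{-l}\,\widehat w_l\left(\Big(\alpha\mp\frac{\nu_n}{\nu_m}\Big)Y\right),
\]
where $\widehat w_l(\xi):=\int w(u)u^{-l}\e(-\xi u)\dd u\ll_A(1+|\xi|)^{-A}$ for every $A$.
The terms with $|\alpha\mp\nu_n/\nu_m|>Y^{\epsilon-1}$, which include all those with the lower sign, contribute $O(Y^{-10})$.
Indeed, only $O(Y^k)$ of them have $\nu_n\leq2\nu_m$, and for $\nu_n>2\nu_m$ the argument of $\widehat w_l$ is at least $\nu_nU/2$ in absolute value.
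In the other terms $\nu_nU\asymp\alpha Y$. Therefore
\begin{equation}\label{eq:Im}
I_m=\nu_m^{-1/2}\sum_{|\nu_n/\nu_m-\alpha|\leq Y^{\epsilon-1}}h(n)\left\{\frac{C_0}2\widehat w_0\left(\Big(\alpha-\frac{\nu_n}{\nu_m}\Big)Y\right)+O\Big(\frac1{\alpha Y}\Big)\right\}+O(Y^{-10}).
\end{equation}

For $Z_0<\nu_m\leq Z_1$ we estimate \eqref{eq:Im} by Lemma \ref{lem:window}, with $W=\alpha\nu_m$ and $\delta=\nu_mY^{\epsilon-1}$. Together with \eqref{eq:bsum} and $\tau>1/2$ this gives
\begin{equation}\label{eq:middle}
\sum_{Z_0<\nu_m\leq Z_1}|b(m)I_m|\ll Y^{3\epsilon}\left(\alpha^{-\tau}Z_0^{1/2-\tau}+\alpha^{-1/2}\frac{Z_1}Y\right).
\end{equation}

For $\nu_m\leq Z_0$, every $n$ in \eqref{eq:Im} satisfies
\[
|nQ^k-mj^k|=mQ^k\Big|\frac nm-\alpha^k\Big|\ll Z_0^kQ^k\alpha^{k-1}Y^{\epsilon-1}=Y^{-(k-1)\epsilon}.
\]
The left-hand side is an integer, so $n/m=\alpha^k$ when $Y$ is large. Using $\widehat w_0(0)=1$, and \eqref{eq:tail} with $Z=Z_0$ and $Z=1/2$, we obtain
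\begin{equation}\label{eq:small}
\sum_{\nu_m\leq Z_0}b(m)I_m=\frac{C_0}2c(\alpha)+O\big(Y^\epsilon\alpha^{-\tau}Z_0^{1/2-\tau}+\alpha^{-\tau-1}Y^{-1}\big).
\end{equation}

Here $\alpha^{-\tau}Y^{-1}\leq Y^{-5/8}$. When the value of $Z_0$ is inserted in $\alpha^{-\tau}Z_0^{1/2-\tau}$, the exponent of $\alpha$ becomes $-1$ for $k=2$ and $-17/30$ for $k=3$.
Thus \eqref{eq:large}, \eqref{eq:middle} and \eqref{eq:small} show that
\[
I(\alpha)-\frac{C_0}2c(\alpha)\ll\alpha^{-1}Y^{4\epsilon}\left((QY^{-1/k})^{\tau-1/2}+Y^{-1/(2k)}\right).
\]
Finally we sum over $j$. Since $(\tau-\frac12)/k=\theta(\tau+\frac12)$ and $\theta\leq1/(2k)$, the total is
\[
\ll Y^{5\epsilon}\left((QY^{-\theta})^{\tau+1/2}+QY^{-\theta}\right),
\]
which is $O(1)$ if $5\epsilon<\theta-\theta_1$.
\end{proof}

We now turn to the arithmetic of $c(\alpha)$. Since $b$ and $h$ are multiplicative,
\[
c(\alpha)=\prod_pc_p(v_p(\alpha)),\qquad c_p(v):=\sum_{l\geq0}b(p^l)h(p^{l+kv})p^{-l/(2k)},
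\]
where $v_p$ is the $p$-adic valuation. We claim that
\begin{equation}\label{eq:local}
\begin{aligned}
|c_p(-1)|&=p^{-1/2}+O(p^{-1}),&\qquad c_p(0)&=1+O(p^{-3/2}),\\
c_p(1)&\ll p^{-3/2},&c_p(v)&\ll p^{-v}\quad(v\geq2).
\end{aligned}
\end{equation}
In cases (B) and (C) this follows from $h(p^{2v})\leq(2v+1)p^{-3v/2}$ for $v\geq0$ and from
\begin{equation}\label{eq:localBC}
c_p(v)=h(p^{2v})-p^{-1/2}h(p^{2v+2}).
\end{equation}
In case (A) the series $\sum_lb(p^l)\xi^l=\prod_{j\geq3}(1-\xi^j)^{-d_j}=1+\xi^3+\cdots$ has non-negative coefficients independent of $p$ and converges for $|\xi|<1$.
Hence $\sum_{l\geq4}b(p^l)p^{-l/2}\ll p^{-2}$.
Since $h(p^l)\leq2p^{-l/3}$, it follows that
\[
c_p(v)=h(p^{3v})+p^{-1/2}h(p^{3v+3})+O(p^{-2-v}),\qquad v\geq-1.
\]
Together with $h(p^3)\leq2p^{-3/2}$ this proves \eqref{eq:local}. Moreover, in case (A),
\begin{equation}\label{eq:positive}
c_p(v)\geq0,\qquad c_p(0)\geq1,\qquad c_p(-1)\geq p^{-1/2}.
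\end{equation}

For squarefree $Q$ and $|\Re s|\leq1/4$, the bounds \eqref{eq:local} give the absolutely convergent expansion
\begin{equation}\label{eq:euler}
\cD_Q(s):=\sum_{j\geq1}c\Big(\frac jQ\Big)\Big(\frac jQ\Big)^{-s}=\prod_{p\mid Q}\Big(\sum_{v\geq-1}\frac{c_p(v)}{p^{vs}}\Big)\prod_{p\nmid Q}\Big(\sum_{v\geq0}\frac{c_p(v)}{p^{vs}}\Big).
\end{equation}
If no prime factor of $Q$ exceeds $z$, they also give
\begin{equation}\label{eq:rankin}
\sum_{j\geq1}\Big|c\Big(\frac jQ\Big)\Big|\Big(\frac jQ\Big)^{1/4}\ll\prod_{p\leq z}\big(1+O(p^{-3/4})\big)\ll\exp(z^{1/4}).
\end{equation}
In particular, the following series converges absolutely and defines a continuous function of period $Q$:
\[
P_Q(u):=\sum_{j\geq1}c\Big(\frac jQ\Big)\cos\Big(\frac{2\pi ju}Q-\vartheta\Big).
\]
The resonance step transfers the values of $P_Q$, with their sign, to $F$.

\begin{prop}\label{prop:resonance}
Fix $0<\theta_0<\theta$. Let $Y$ be large, let $z:=\theta_0\log Y$, and let $Q$ be a product of distinct primes not exceeding $z$. Then, for either choice of sign,
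\[
\sup_{y\in[Y,5Y/4]}\big(\pm F(y)\big)\geq\pm I(0)+C\max_{u\in\mathbb{R}}\big(\pm P_Q(u)\big)+O\big(\exp(z^{1/4})\big).
\]
\end{prop}

\begin{proof}
By the prime number theorem $Q\leq Y^{\theta_0+o(1)}$, so Proposition \ref{prop:coefficients} applies. Given $u\in\mathbb{R}$, we take the resonator
\[
R(y):=\frac1{\sqrt Q}\sum_{j=0}^{Q-1}\e\Big(\frac{j(y-u)}Q\Big),\qquad|R(y)|^2=\sum_{|j|<Q}\Big(1-\frac{|j|}Q\Big)\e\Big(\frac{j(u-y)}Q\Big),
\]
and consider
\[
J_1:=\frac1Y\int F(y)|R(y)|^2w\Big(\frac yY\Big)\dd y,\qquad J_2:=\frac1Y\int|R(y)|^2w\Big(\frac yY\Big)\dd y.
\]
The decay of $\widehat w_0$ gives $J_2=1+O(Y^{-10})$. Trivially $J_1\ll Y^k$, and so $J_1/J_2=J_1+O(1)$.
Since $F$ is real, Proposition \ref{prop:coefficients} yields
\begin{align*}
J_1&=I(0)+2\Re\sum_{j=1}^Q\Big(1-\frac jQ\Big)\e\Big(\frac{ju}Q\Big)I\Big(\frac jQ\Big)\\
&=I(0)+C\sum_{j=1}^Q\Big(1-\frac jQ\Big)c\Big(\frac jQ\Big)\cos\Big(\frac{2\pi ju}Q-\vartheta\Big)+O(1).
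\end{align*}
The last sum differs from $P_Q(u)$ by at most $\sum_{j\geq1}|c(j/Q)|\min(1,j/Q)$, which is $O(\exp(z^{1/4}))$ by \eqref{eq:rankin}.
All these estimates are uniform in $u$. The proposition follows because $J_1/J_2$ is an average of $F$ over $[Y,5Y/4]$ with a non-negative weight.
\end{proof}

In the two proofs below we choose $\theta_0<\theta$ with $c<2\sqrt{\theta_0/k}$. This is possible because $2\sqrt{\theta/k}$ equals $\sqrt{2/27}$ in case (A) and $1/\sqrt2$ in cases (B) and (C).
We put $Y:=\lambda X^{1/k}$ and $z:=\theta_0\log Y$.
If $y\in[Y,5Y/4]$, then $x=(y/\lambda)^k$ lies in $[X,2X]$ and $E(x)=\lambda^{1/2}x^{1/(2k)}F(y)$.
By the prime number theorem,
\begin{equation}\label{eq:Sigma}
\Sigma:=\sum_{p\leq z}\frac1{\sqrt p}\sim\frac{2\sqrt z}{\log z}\sim2\sqrt{\frac{\theta_0}k}\,\log\cL(X),
\end{equation}
and the error term in Proposition \ref{prop:resonance} is $e^{o(\Sigma)}$.

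\begin{proof}[Proof of Theorems \ref{thm:abelian} and \ref{thm:general}]
Theorem \ref{thm:abelian} is the case $d_j=1$, $j\geq1$, of Theorem \ref{thm:general}, so we work in case (A).
By Mellin inversion,
\[
\frac1Y\int w\Big(\frac yY\Big)y^{-1/2}\sum_{\lambda\nu_n\leq y}f(n)\dd y=\frac1{2\pi i}\int_{(2)}D(s)\frac{Y^{3s-1/2}}{\lambda^{3s}}\left(\int w(u)u^{3s-1/2}\dd u\right)\frac{\mathrm{d}s}s.
\]
We move the contour to $\Re s=3/20$. This is allowed because $\prod_{j\geq7}\zeta(js)^{d_j}$ is holomorphic and bounded for $\Re s\geq3/20$.
The poles at $1,\frac12,\dots,\frac15$ account for $M$, and the pole at $\frac16$ has order at most $6$. Hence
\begin{equation}\label{eq:zerofrequency}
I(0)\ll(\log Y)^5.
\end{equation}

By \eqref{eq:local} we can fix a prime $p_0$ so large that
\[
\varrho:=\frac{c_{p_0}(0)}{p_0-1}-\sum_{v\geq1}c_{p_0}(v)>0.
\]
Let $Q$ be the product of all primes $p\leq z$ other than $p_0$, and let $\Pi$ be the product in \eqref{eq:euler} at $s=0$ with the factor at $p_0$ omitted. From \eqref{eq:positive} we get
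\[
\Pi\geq\prod_{p\mid Q}(1+p^{-1/2})=e^{(1+o(1))\Sigma}.
\]
Since $\vartheta=\pi/4$, we have
\[
P_Q(0)=\frac\Pi{\sqrt2}\sum_{v\geq0}c_{p_0}(v)\geq\frac\Pi{\sqrt2}.
\]
To find negative values we average over the points $u=rQ/p_0$, $1\leq r<p_0$.
The mean of $\cos(2\pi jr/p_0-\pi/4)$ over these $r$ is $1/\sqrt2$ if $p_0\mid j$, and $-1/(\sqrt2(p_0-1))$ otherwise. As $p_0\nmid Q$, it follows that
\[
\frac1{p_0-1}\sum_{r=1}^{p_0-1}P_Q\Big(\frac{rQ}{p_0}\Big)=\frac\Pi{\sqrt2}\left(\sum_{v\geq1}c_{p_0}(v)-\frac{c_{p_0}(0)}{p_0-1}\right)=-\frac{\varrho\,\Pi}{\sqrt2}.
\]
Thus $\max_u(\pm P_Q(u))\geq e^{(1+o(1))\Sigma}$ for both signs.
Proposition \ref{prop:resonance}, \eqref{eq:Sigma} and \eqref{eq:zerofrequency} complete the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:primitive}]
We are in case (B) or (C), and we take $Q:=\prod_{p\leq z}p$.
Let $|s|\leq1/4$. By \eqref{eq:localBC}, the factor of \eqref{eq:euler} at a prime $p\leq z$ is
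\[
(1-p^{s-1/2})\sum_{v\geq0}f_0(p^{2v})\xi^v,\qquad\xi:=p^{-3/2-s}.
\]
The sum equals $(1-\xi)^{-1}$ or $(1+\xi)(1-\xi)^{-2}$, and $|\xi|\leq p^{-5/4}$. The factors at $p>z$ are $1+O(p^{-5/4})$. Hence, for large $z$,
\begin{equation}\label{eq:DQ}
|\cD_Q(s)|\asymp\prod_{p\leq z}|1-p^{s-1/2}|.
\end{equation}
This is $O(1)$ for real $s$, but a small imaginary part reverses the sign of most of the terms $p^{s-1/2}$. Put
\[
\sigma:=\frac1z,\qquad t:=\frac\pi{\log z},\qquad s_0:=\sigma+it.
\]
We have $p^{s_0}=-1+o(1)$ uniformly for $z/(\log z)^3<p\leq z$, and the smaller primes contribute $o(\Sigma)$ to $\Sigma$. Taking logarithms in \eqref{eq:DQ}, we find
\begin{equation}\label{eq:twist}
\log|\cD_Q(s_0)|=-\sum_{p\leq z}\frac{\Re p^{s_0}}{\sqrt p}+O(\log\log z)=(1+o(1))\Sigma.
\end{equation}

For $s\in\{\sigma,s_0\}$ define
\[
\Phi(s):=\int_0^\infty P_Q(u)u^{s-1}e^{-u/Q^2}\dd u.
\]
If $\alpha\geq1/Q$, then
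\[
\int_0^\infty\e(\pm\alpha u)u^{s-1}e^{-u/Q^2}\dd u=\frac{\Gamma(s)}{(Q^{-2}\mp2\pi i\alpha)^s}=\frac{\Gamma(s)e^{\pm i\pi s/2}}{(2\pi\alpha)^s}\big(1+O(Q^{-1})\big),
\]
and $\alpha^{-\sigma}\leq Q^{1/2}\alpha^{1/4}$. We integrate term by term and use \eqref{eq:rankin} together with $\log Q\sim z$. The result is
\[
\Phi(s)=\Gamma(s)\left((2\pi)^{-s}\cos\Big(\frac{\pi s}2-\vartheta\Big)\cD_Q(s)+O(1)\right).
\]
Since $s_0\to0$ and $|\cos\vartheta|=1/\sqrt2$, it follows from \eqref{eq:DQ} and \eqref{eq:twist} that $\Phi(\sigma)\ll z$ and $|\Phi(s_0)|=e^{(1+o(1))\Sigma}$.
Consider now the non-negative weights
\[
W_\pm(u):=\big(1\pm\cos(t\log u-\arg\Phi(s_0))\big)u^{\sigma-1}e^{-u/Q^2}.
\]
They satisfy
\[
\int_0^\infty P_Q(u)W_\pm(u)\dd u=\Phi(\sigma)\pm|\Phi(s_0)|,\qquad\int_0^\infty W_\pm(u)\dd u\leq2\Gamma(\sigma)Q^{2\sigma}\ll z.
\]
Therefore $\max_u(\pm P_Q(u))\geq e^{(1+o(1))\Sigma}$, and Proposition \ref{prop:resonance} gives
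\begin{equation}\label{eq:bothsigns}
\sup_{y\in[Y,5Y/4]}\big(\pm F(y)\big)\geq\pm I(0;Y)+e^{(1+o(1))\Sigma}
\end{equation}
for both signs. Choosing the sign for which $\pm I(0;Y)\geq0$ and recalling \eqref{eq:Sigma}, we obtain the second assertion of the theorem.

The first assertion will follow from \eqref{eq:bothsigns} once we show that, for each sign, $\pm I(0;Y)>-1$ for arbitrarily large $Y$.
We use Landau's theorem \cite[Lemma 15.1]{MV}: if $A(Y)$ is continuous and eventually of one sign, and $\int_1^\infty A(Y)Y^{-s-1}\dd Y$ has a finite abscissa of convergence, then the function so defined is singular at that real point.

Let $\Psi(s)$ be $\varphi(s)/(s\zeta(s))$ minus its principal part at $s=2$.
This function is meromorphic in the plane. It is regular on the positive real axis, since $\zeta$ has no zeros there.
For $\Re s>3/2$ we have $\int_1^\infty F(y)y^{-s-1}\dd y=\Psi(s+\frac12)$, and so
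\[
\int_1^\infty I(0;Y)Y^{-s-1}\dd Y=\int w(u)u^s\left(\Psi(s+\tfrac12)-\int_1^uF(y)y^{-s-1}\dd y\right)\dd u.
\]
The right-hand side is meromorphic and is regular at every real $s\geq0$.
If $\pm I(0;Y)\leq-1$ for all large $Y$, the left-hand side would have its abscissa of convergence in $[0,3/2]$. This contradicts Landau's theorem.
\end{proof}

\section{Applications}\label{sec:applications}

Theorem \ref{thm:general} covers two problems that are often studied alongside the abelian group problem.
One is the three-dimensional divisor problem of type $(1,2,3)$. The other is the enumeration of finite semisimple rings, for which we refer to Knopfmacher \cite{Knopfmacher}.

\begin{cor}
Let $f(n)$ be either the number of solutions of $n_1n_2^2n_3^3=n$ in positive integers or the number of isomorphism classes of semisimple rings with $n$ elements.
Let $M(x)$ be as in Theorem \ref{thm:general}. Then, for any fixed $0<c<\sqrt{2/27}$,
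\[
\sum_{n\leq x}f(n)-M(x)=\Omega_\pm\big(x^{1/6}\cL(x)^c\big).
\]
\end{cor}

\begin{proof}
In the first case take $d_j=0$ for $j\geq4$.
In the second, Wedderburn's theorems show that the generating series is $\prod_{r,m\geq1}\zeta(rm^2s)$. Thus $d_j$ is the number of squares dividing $j$, and the hypotheses of Theorem \ref{thm:general} hold.
\end{proof}

Next let $T(x)$ be the number of primitive Pythagorean triangles with hypotenuse at most $x$. Lehmer \cite{Lehmer} proved that $T(x)\sim x/(2\pi)$.

\begin{cor}
For any fixed $0<c<1/\sqrt2$,
\[
E_T(x):=T(x)-\frac x{2\pi}=\Omega_\pm\big(x^{1/4}\cL(x)^c\big).
\]
\end{cor}

\begin{proof}
For $x\geq1$, the disc $m^2+n^2\leq x$ contains $8T(x)+4$ primitive lattice points whose coordinates have opposite parity.
The map $(m,n)\mapsto(m+n,m-n)$ is a bijection from the primitive points of this kind to the primitive points with two odd coordinates, and it doubles $m^2+n^2$. Hence
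\[
P^*(x)=8E_T(x)+8E_T(x/2)+8,\qquad x\geq2,
\]
and the claim follows from Theorem \ref{thm:primitive}.
\end{proof}

\section{The link to averages over progressions}

The weight $|R(y)|^2$ in Proposition \ref{prop:resonance} is a Fej\'er kernel, concentrated near the progression $y\equiv u\pmod Q$.
Our use of the resonance method is therefore a smoothed way of averaging $F$ over a progression whose modulus has many prime factors.
Averages of this kind were used by Erd\H{o}s and Shapiro \cite{ErdosShapiro} for the error term in the mean value of Euler's function, and they underlie Maier's theorem \cite{Maier} on primes in short intervals.
Deducing oscillation from the size of an Euler product away from the real axis, as we did with \eqref{eq:twist}, is also familiar in that subject; see Granville and Soundararajan \cite{GS}.
The integrals $I(\alpha)$ are smoothed analogues of the non-linear twists studied by Kaczorowski and Perelli \cite{KP}. The feature of Proposition \ref{prop:coefficients} that we need is its uniformity in the denominator of $\alpha$.

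The shape of our bounds cannot be improved by another choice of the squarefree modulus. Indeed, \eqref{eq:local} gives
\[
\max_{u\in\mathbb{R}}|P_Q(u)|\ll\prod_{p\mid Q}\big(1+p^{-1/2}+O(p^{-1})\big)\leq\cL(Q)^{2+o(1)},
\]
because $\sum_{p\mid Q}p^{-1/2}$ is at most the corresponding sum over the first $\omega(Q)$ primes, and these do not exceed $(1+o(1))\log Q$.
The moduli of Section \ref{sec:proofs} attain this bound with both signs.

The constants, on the other hand, depend on the range of $Q$ in Proposition \ref{prop:coefficients}, and we do not claim that they are best possible.
If that proposition held for every $\theta_1<1$, the same proofs would allow any $c<2/\sqrt3$ in Theorem \ref{thm:abelian} and any $c<\sqrt2$ in Theorem \ref{thm:primitive}.
We leave open whether the normalised error terms are bounded above by a fixed power of $\cL(x)$.

\end{document}
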